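\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\lab}{\operatorname{lab}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{List Decoding of Explicit Lattices Near the Minkowski Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
Let $r$ be the radius of a ball whose volume equals the determinant of an $N$-dimensional lattice. The minimum distance of the lattice is at most $2r$ (Minkowski), and list decoding with polynomial lists is impossible at radius $(1+\eps)r$. Polynomial-time decoders have been given for several explicit lattice families, but their radius is $o(r)$. The best result we know of loses a factor $(\log N)^{\eps}$.

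We reduce this loss to a constant, and show that the constant can be small.
\begin{itemize}
\item For every integer $p\ge1$ and every $\eps>0$, there are explicit lattices with $\ell_p$ minimum distance at least $(e^{-1/p}-\eps)r$. They can be list decoded up to that same radius, with lists of constant size, in time $N^{O_{p,\eps}(1)}$.
\item For the Euclidean norm this radius is $0.606\,r$. It exceeds the packing radius $(1/2+o(1))r$ of the densest lattices known to exist in high dimension.
\item A single explicit family can be uniquely decoded up to radius $\Omega(r)$, in all $\ell_p$ norms at once, in fixed polynomial time.
\end{itemize}

Our decoder is organized as a cascade, with intermediate lists pruned as in the decoder of Jeronimo, Quintana, Srivastava and Tulsiani for Ta-Shma's codes. Each level of the cascade handles one scale of the error, and the costs of the levels form a convergent series.

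\section{Introduction}

A lattice is a linear code for real-valued noise. Its determinant measures redundancy, and its minimum distance $\lambda_1$ measures tolerance to noise. To compare the two in the $\ell_p$ norm, let the \emph{effective radius} $r_p(\Lambda)$ of a lattice $\Lambda\subseteq\R^N$ be the radius of an $\ell_p$ ball of volume $\det\Lambda$. For example,
\[
r_2(\Lambda)=(1+o(1))\sqrt{N/(2\pi e)}\cdot(\det\Lambda)^{1/N}.
\]
Minkowski's theorem gives $\lambda_1\le 2r_p$, and the Minkowski--Hlawka theorem shows non-constructively that $\lambda_1\ge(1-o(1))r_p$ is attainable (see~\cite{CS99}). A randomly placed ball of radius $(1+\eps)r_p$ contains $(1+\eps)^N$ lattice points on average. Thus $r_p$ is also the limit for list decoding.

Explicit lattices with $\lambda_1=\Omega(r_2)$ go back to Litsyn and Tsfasman~\cite{LT87}. The lattices for which efficient decoders have been given are considerably sparser. The Barnes--Wall decoders~\cite{MN08,GP12} work at radius $\Theta(r_2/N^{1/4})$. Ducas and Pierrot~\cite{DP19} reduced the loss to $O(\log N)$, and Mook and Peikert~\cite{MP22} reduced it to $O(\sqrt{\log N})$ (see also~\cite{BP23}). Kirshanova and Malygina~\cite{KM24} reached $(\log N)^{\eps+o(1)}$ for every $\eps>0$. This line of work leaves the following question.
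\begin{center}
\emph{Can an explicit lattice be decoded efficiently within a constant factor of Minkowski's bound?}
\end{center}

We show that it can, and that list decoding comes within a factor $e^{1/p}$ of the information-theoretic limit.

\begin{theorem}[List Decoding]\label{thm:main}
Fix an integer $p\ge1$ and $\eps>0$. For every sufficiently large $N$ there are an explicit lattice $\Lambda\subseteq\Z^N$ and a radius $R\ge(e^{-1/p}-\eps)\,r_p(\Lambda)$ with
\begin{enumerate}[(i)]
\item $\ell_p$ minimum distance at least $R$,
\item at most $O_{p,\eps}(1)$ lattice points in every $\ell_p$ ball of radius $R$, and
\item a deterministic algorithm that lists these points, given the center, in time $N^{O_{p,\eps}(1)}$.
\end{enumerate}
A basis of $\Lambda$ is computable within the same time bound.
\end{theorem}

If any constant factor is acceptable, a part of the construction already gives an absolute exponent.

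\begin{theorem}[Fixed Polynomial Time]\label{thm:fixed}
There is an absolute constant $c>0$ such that, for every sufficiently large $N$, one can construct in time $N^{O(1)}$ a lattice $T\subseteq\Z^N$ with the following properties. For every $p\in[1,\infty]$, it has
\begin{enumerate}[(i)]
\item $\ell_p$ minimum distance greater than $R_p:=c\,N^{1/p}(\det T)^{1/N}$, and
\item a deterministic unique decoder for $\ell_p$ radius $R_p$ that runs in time $N^{O(1)}$.
\end{enumerate}
\end{theorem}

Minkowski's theorem bounds the $\ell_p$ minimum distance of $T$ by $N^{1/p}(\det T)^{1/N}$, so Theorem~\ref{thm:fixed} is optimal up to the value of $c$. Theorem~\ref{thm:main} does not reach the radius $(1-\eps)r_p$, and we do not know how to remove the factor $e^{1/p}$. We have made no attempt to optimize its list size or the exponent in its running time.

\medskip
\noindent\textbf{Cascades.}\enspace
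To decode Ta-Shma's codes, Jeronimo, Quintana, Srivastava and Tulsiani~\cite{JQST20} write one long lifting operation as a sequence of short ones. They call a list decoder with constant parameters at each level, and prune its output before moving on. Our decoder has a similar shape, on a chain of sublattices, and borrows their pruning step. The task that is too expensive to perform in one step is now the correction of an error whose entries may have any size up to about $N^{1/p}$. One level of our cascade only has to deal with entries of one size. We do not need the Sum-of-Squares machinery of~\cite{JQST20}.

\medskip
\noindent\textbf{Multilevel constructions.}\enspace
The components of the cascade have a long history. The first levels form a generalized concatenated code in the sense of Blokh and Zyablov~\cite{BZ82}. The closest earlier argument is that of Guruswami and Rudra~\cite{GR09}, who combined nested inner codes with list recovery of folded Reed--Solomon codes to list decode binary codes up to the Blokh--Zyablov bound. The constant $e^{-1/p}$ is the counterpart of that bound for lattices. Our inner map is analyzed by the linear independence argument of Zyablov and Pinsker~\cite{ZP81}.

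A concatenated code over a fixed alphabet gives a lattice with vectors of constant length, so about $\log N$ further levels are needed. These follow Construction~D$'$ of Barnes and Sloane~\cite{BS83}. They are decoded one binary digit at a time, as is done for Construction~D in~\cite{MP22}. Theorem~\ref{thm:fixed} uses only these classical components. Its point is that the levels may use unrelated codes, each suited to its own error rate.

\medskip
\noindent\textbf{Known results for packings.}\enspace
For $p=2$, the lattices of Theorem~\ref{thm:main} have packing density at least $2^{-1.722N}$ once $\eps$ is small. The polynomial-time constructible lattices of~\cite{LT87} have density $2^{-2.30N}$. Denser packings are known if one gives up the lattice structure or the efficient construction (see~\cite{LT87,CS99}). Table~\ref{tab:cmp} summarizes the Euclidean results, to the best of our knowledge.

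\begin{table}[h]
\centering\small
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Source}&\textbf{Explicit}&$\lambda_1/r_2$&\textbf{Efficient decoding radius}$/r_2$\\
\hline
Minkowski--Hlawka&no&$1-o(1)$&none given\\
\cite{LT87}&yes&$0.40$&none given\\
\cite{MN08,GP12}&yes&$\Theta(N^{-1/4})$&$\Theta(N^{-1/4})$\\
\cite{DP19}&yes&$\Omega(1/\log N)$&$\Omega(1/\log N)$\\
\cite{MP22,BP23}&yes&$\Omega(1/\sqrt{\log N})$&$\Omega(1/\sqrt{\log N})$\\
\cite{KM24}&yes&$(\log N)^{-\eps-o(1)}$&$(\log N)^{-\eps-o(1)}$\\
\hline
this paper&yes&$0.606$&$0.606$ (list decoding)\\
\hline
\end{tabular}
\caption{Guarantees for lattices in the Euclidean norm.}\label{tab:cmp}
\end{table}

\section{Preliminaries and Notation}

\subsection{Lattices}

All our lattices are subgroups $\Lambda\subseteq\Z^N$ of finite index, and $\det\Lambda$ is that index. In particular, $\det(\Lambda\cap\Lambda')\le\det\Lambda\cdot\det\Lambda'$. We specify lattices by systems of linear congruences. A basis can then be computed in polynomial time using the Hermite normal form. Received words are rational vectors, and running times suppress a factor polynomial in the bit length of their entries.

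\subsection{Volumes}

Put
\[
\omega_p:=2\,\Gamma(1+1/p)\,(pe)^{1/p}\ \ge\ 1 .
\]
The unit $\ell_p$ ball in $\R^b$ has volume $(2\Gamma(1+1/p))^b/\Gamma(1+b/p)$. Since $\Gamma(1+x)\ge(x/e)^x$, the ball of radius $t\,b^{1/p}$ has volume at most $(\omega_pt)^b$. Stirling's formula also gives
\begin{equation}\label{eq:reff}
r_p(\Lambda)=(1+o(1))\,N^{1/p}(\det\Lambda)^{1/N}/\omega_p\qquad(N\to\infty).
\end{equation}

\begin{fact}\label{fact:count}
At most $(\omega_p(t+1/2))^b$ vectors $z\in\Z^b$ satisfy $\norm{z}_p\le t\,b^{1/p}$.
\end{fact}
\begin{proof}
The open unit cubes centered at these vectors are disjoint. They all lie in the ball of radius $(t+1/2)b^{1/p}$.
\end{proof}

\subsection{Folded Reed--Solomon Codes}

Let $g$ generate $\F_Q^*$, and suppose $sn<Q$. For $0\le\kappa\le sn$, the code $\mathrm{FRS}(\kappa)\subseteq(\F_Q^s)^n$ encodes a polynomial $f$ of degree less than $\kappa$ by the symbols
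\[
\big(f(g^{s(v-1)}),f(g^{s(v-1)+1}),\dots,f(g^{sv-1})\big),\qquad v\in[n].
\]
It is $\F_Q$-linear of dimension $\kappa$. A nonzero codeword has fewer than $\kappa/s$ zero symbols. We use the following list recovery theorem.

\begin{fact}[\cite{GR08,GW13,KRSW18}]\label{fact:frs}
For every $\ell\ge1$ and $\eta\in(0,1)$ there are integers $s=s(\ell,\eta)$ and $K=K(\ell,\eta)$ such that the following holds for all $Q,n,\kappa$ as above. Let $S_1,\dots,S_n\subseteq\F_Q^s$ have size at most $\ell$ each. Then at most $K$ codewords $c\in\mathrm{FRS}(\kappa)$ satisfy $c_v\in S_v$ for at least $(\kappa/(sn)+\eta)n$ indices $v$. These codewords can be found deterministically in time $Q^{O_{\ell,\eta}(1)}$.
\end{fact}

The algorithm of~\cite{GW13} returns an affine subspace of dimension $O(\ell/\eta)$ containing the list, and we enumerate that subspace. The constant bound on the list size is from~\cite{KRSW18}.

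\section{Proof Overview}

Suppose that a lattice point $x\in\Z^N$ is corrupted by an error $z$ with $\norm{z}_p\le\rho N^{1/p}$, where $\rho$ is a large constant. A determinant of about $(\omega_p\rho)^N$ is necessary for list decoding. We aim for $(e^{1/p}\omega_p\rho)^N$.

\paragraph{Short blocks.}
Split the coordinates into blocks of length $b=O(\log N)$. On one block we can afford to search for a nearly optimal linear hash. Knowing about $b\ln(\omega_pt)$ nats of the hash of $x$ then leaves only a constant number of candidates for the block, provided the error on it has norm at most $tb^{1/p}$. If errors were spread evenly over the blocks, we would set that much of the hash to zero, with $t=\rho$, and be done.

\paragraph{One level for each scale.}
The adversary may instead concentrate the error. By Markov's inequality, however, it exceeds $u\rho b^{1/p}$ on at most a $u^{-p}$ fraction of the blocks. Suppose we know enough of the hash to handle errors up to scale $u$. On all but a $u^{-p}$ fraction of the blocks we then have a short list for the next piece of the hash. We require these pieces to form a codeword of an outer code with redundancy about $u^{-p}$. List recovery supplies the piece on every block, and we move on to a slightly larger scale. The total cost per coordinate is about
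\[
\ln(\omega_p\rho)+\int_1^\infty u^{-p}\,\frac{du}{u}=\ln(\omega_p\rho)+\frac1p .
\]
This is where $e^{1/p}$ comes from.

\paragraph{Keeping the lists short.}
There are about $\log N$ scales, and multiplying the list size at each of them would not give constant lists. We therefore use list recovery for only a constant number of levels, pruning after each. These levels determine $x$ modulo a constant prime $P\gg\rho$. Errors comparable to $P$ are rare, so the remaining levels can afford codes with far from optimal redundancy and unique decoders. It suffices that correcting a $\delta$ fraction of errors costs redundancy $O(\delta^{1/5})$, uniformly in $N$. Using BCH codes throughout would cost about $\delta\log N$, and this is the source of the loss in~\cite{MP22}.

\section{Lattice Cascading}\label{sec:cascade}

Here we state the two building blocks and assemble the lattice. The building blocks are constructed in Section~\ref{sec:blocks}, and the parameters are fixed in Section~\ref{sec:params}.

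\subsection{The Tail of the Cascade}

The following lattice handles the large scales.

\begin{lemma}[Tail Lattice]\label{lem:tail}
There are absolute constants $\alpha_0,c_1,N_0>0$ such that the following holds for all rational $\alpha\in(0,\alpha_0]$ and all $N\ge N_0$. One can construct in time $N^{O(1)}$ a lattice $T_\alpha\subseteq\Z^N$ with these properties.
\begin{enumerate}[(i)]
\item $\det T_\alpha\le2^{c_1\alpha^{1/5}N}$, and $2^I\Z^N\subseteq T_\alpha$ for a known integer $I=O(\log N)$.
\item A deterministic $N^{O(1)}$-time algorithm, given $y$, outputs $x$ whenever $x\in T_\alpha$ and $\norm{y-x}_1\le\alpha N$.
\end{enumerate}
\end{lemma}

The argument for (ii) applies to all real $y$, so there is at most one such $x$. Taking $y=0$ shows that every nonzero vector of $T_\alpha$ has $\ell_1$ norm greater than $\alpha N$.

\subsection{The Inner Map}

The constant parameters are an odd prime $P$, an even integer $B\ge2$, and $\eta\in(0,1)$. From them we define
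\[
\theta:=P^{1/B},\quad J:=B/2,\quad \ell:=P^B,\quad s:=s(\ell,\eta),\quad
\rho:=\Big\lfloor\frac{\sqrt P}{\theta\,\omega_p}\Big\rfloor-1,\quad\alpha:=\frac{\rho}{P}.
\]
We assume that $\rho\ge1$ and $\alpha\le\alpha_0$. The growing parameters are integers $\nu$ and $n$, and we put
\[
Q:=P^\nu,\qquad m:=s\nu,\qquad b:=Bm,\qquad N:=nb .
\]
We assume that $1/\eta\le sn<Q$, $m\ge2$, $P^m>2B$ and $N\ge N_0$. Note that $\theta^b=P^m$ and $P^b=Q^{sB}$. We identify $\F_P^m$ with $\F_Q^s$ by an $\F_P$-linear isomorphism.

Given a linear map $H:\F_P^b\to\F_P^b$, we split its output as
\[
H=(h_0,h_1,\dots,h_J),
\]
where $h_0$ has $b/2$ coordinates and every other $h_j$ has $m$ coordinates. The prefix $\pi_j:=(h_0,\dots,h_j)$ has $k_j:=b/2+jm$ coordinates, and $\pi_J=H$. We apply these maps to integer vectors by first reducing modulo $P$. The set of errors at scale $j$ is
\[
\Bb_j:=\{z\bmod P\ :\ z\in\Z^b,\ \norm{z}_p\le\theta^j\rho\,b^{1/p}\}\subseteq\F_P^b .
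\]
Membership in $\Bb_j$ can be tested on the representative with entries in $(-P/2,P/2)$.

\begin{lemma}[Inner Map]\label{lem:inner}
In time $P^{O(Bb)}$ one can find an invertible linear map $H$ such that, for every $0\le j<J$,
\begin{enumerate}[(i)]
\item $\pi_j(w)\ne0$ for every nonzero $w\in\Bb_j$, and
\item $\pi_j$ takes each value at most $\ell$ times on $\Bb_j$.
\end{enumerate}
\end{lemma}

\subsection{The Construction}

For $1\le j\le J$, let
\[
\delta_j:=\theta^{-p(j-1)},\qquad
\kappa_j:=\max\{0,\lfloor(1-\delta_j-\eta)sn\rfloor\},\qquad
\Cc_j:=\mathrm{FRS}(\kappa_j)\subseteq(\F_P^m)^n .
\]
These codes have the following properties.
\begin{itemize}
\item[(C1)] $\Cc_j$ is $\F_P$-linear of codimension at most $(\delta_j+2\eta)mn$.
\item[(C2)] A codeword of $\Cc_j$ with at least $(1-\delta_j)n$ zero symbols is zero.
\item[(C3)] Given lists of size at most $\ell$, at most $K=K(\ell,\eta)$ codewords agree with them in at least $(1-\delta_j)n$ positions. These can be found in time $Q^{O_{\ell,\eta}(1)}$.
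\end{itemize}
Property (C1) uses $sn\ge1/\eta$. Properties (C2) and (C3) are trivial if $\kappa_j=0$. Otherwise they follow from $\kappa_j/(sn)+\eta\le1-\delta_j$ and Fact~\ref{fact:frs}.

\begin{definition}[Lattice Cascade]
Write $x\in\Z^N$ as $(x_1,\dots,x_n)$ with $x_v\in\Z^b$. Define
\begin{align*}
\Lambda_0&:=\{x\in\Z^N:\ h_0(x_v)=0\text{ for all }v\},\\
\Lambda_j&:=\{x\in\Lambda_{j-1}:\ (h_j(x_v))_{v\in[n]}\in\Cc_j\}\qquad(1\le j\le J),\\
\Lambda&:=\Lambda_J\cap T_\alpha .
\end{align*}
The \emph{label} of $x$ at level $j$ is $\lab_j(x):=(\pi_j(x_v))_{v\in[n]}$.
\end{definition}

The label map is additive, and $\lab_j(x)$ determines whether $x\in\Lambda_j$. Since $H$ is invertible, $\lab_J(x)$ determines $x\bmod P$.

\begin{lemma}[Determinant]\label{lem:det}
We have $(\det\Lambda)^{1/N}\le e^{1/p}\sqrt P\cdot\theta\,P^{\eta}\,2^{c_1\alpha^{1/5}}$.
\end{lemma}
\begin{proof}
The index of $\Lambda_0$ in $\Z^N$ is $P^{N/2}$. By (C1) and the identity $P^{mn}=\theta^N$, the index of $\Lambda_j$ in $\Lambda_{j-1}$ is at most $\theta^{(\delta_j+2\eta)N}$. Also $\theta^{2\eta J}=P^\eta$.

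Put $u=p\ln\theta$. Using $u/(1-e^{-u})\le1+u$, we get
\[
\ln\theta\cdot\sum_{j=1}^J\delta_j\ \le\ \frac1p\cdot\frac{u}{1-e^{-u}}\ \le\ \frac1p+\ln\theta .
\]
Hence $(\det\Lambda_J)^{1/N}\le e^{1/p}\sqrt P\,\theta P^\eta$. Intersecting with $T_\alpha$ contributes the last factor, by Lemma~\ref{lem:tail}.
\end{proof}

\section{List Decoding of the Cascade}\label{sec:decode}

Both the distance bound and the decoder rest on the following form of Markov's inequality.

\begin{fact}\label{fact:markov}
If $z\in\Z^N$ satisfies $\norm{z}_p\le\rho N^{1/p}$ and $1\le j\le J$, then $(z_v\bmod P)\in\Bb_{j-1}$ for at least $(1-\delta_j)n$ blocks $v$.
\end{fact}
\begin{proof}
Any other block has $\norm{z_v}_p^p>b\rho^p/\delta_j$, whereas $\sum_v\norm{z_v}_p^p\le nb\rho^p$.
\end{proof}

\subsection{Minimum Distance}

\begin{lemma}\label{lem:dist}
Let $\norm{x}_p\le\rho N^{1/p}$. If $x\in\Lambda_j$, then $\lab_j(x)=0$. If $x\in\Lambda$, then $x=0$.
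\end{lemma}
\begin{proof}
We induct on $j$. The case $j=0$ is the definition of $\Lambda_0$. For $j\ge1$, the induction hypothesis gives $\pi_{j-1}(x_v)=0$ for all $v$. By Fact~\ref{fact:markov} and Lemma~\ref{lem:inner}(i), at least $(1-\delta_j)n$ blocks satisfy $x_v\equiv0\pmod P$. The codeword $(h_j(x_v))_v\in\Cc_j$ vanishes on these blocks, so it is zero by (C2). Hence $\lab_j(x)=0$.

Now let $x\in\Lambda$. Then $\lab_J(x)=0$, so $x=Px'$ with $x'\in\Z^N$. The group $\Z^N/T_\alpha$ has order a power of two and $P$ is odd, so $x'\in T_\alpha$. By H\"older's inequality,
\[
\norm{x'}_1\le N^{1-1/p}\norm{x}_p/P\le\alpha N .
\]
Lemma~\ref{lem:tail} now gives $x'=0$.
\end{proof}

\subsection{Decoding One Level}

Fix a received word $y$ and a radius $R\le(\rho-1/2)N^{1/p}$ with $R^p$ rational. The decoder computes in turn the lists
\[
\Ll_j:=\{\lab_j(x)\ :\ x\in\Lambda_j,\ \norm{y-x}_p\le R\},\qquad j=0,1,\dots,J .
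\]

We first describe the \emph{pruning test}. Given a candidate label $\sigma=(\sigma_v)_v$ at level $j$, the test decides whether some $x\in\Z^N$ with $\lab_j(x)=\sigma$ lies within distance $R$ of $y$. The least value of $\norm{y-x}_p^p$ over such $x$ is a sum of independent minima, one for each block. On block $v$, enumerate the residues $w\in\F_P^b$ with $\pi_j(w)=\sigma_v$. For each of them, the integer vector congruent to $w$ that is closest to $y_v$ is found by coordinatewise rounding. The test therefore takes time $P^bN^{O(1)}$. Applied to the zero label, it determines $\Ll_0\subseteq\{0\}$.

\begin{lemma}[Decoding Step]\label{lem:step}
For $1\le j\le J$ we have $|\Ll_j|\le K|\Ll_{j-1}|$. Given $\Ll_{j-1}$, we can compute $\Ll_j$ in time $|\Ll_{j-1}|\cdot(QN)^{O(1)}$, where the exponent depends only on $P,B,\eta$.
\end{lemma}
\begin{proof}
Let $y'\in\Z^N$ be the coordinatewise rounding of $y$. For each $\sigma\in\Ll_{j-1}$ we proceed as follows.
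\begin{enumerate}
\item For every block $v$, form the list
\[
S_v:=\{h_j(y'_v)-h_j(w)\ :\ w\in\Bb_{j-1},\ \pi_{j-1}(w)=\pi_{j-1}(y'_v)-\sigma_v\}.
\]
By Lemma~\ref{lem:inner}(ii), $|S_v|\le\ell$.
\item Using (C3), find the at most $K$ codewords $c\in\Cc_j$ with $c_v\in S_v$ for at least $(1-\delta_j)n$ blocks.
\item For each such $c$, keep the label $((\sigma_v,c_v))_v$ if it passes the pruning test.
\end{enumerate}

Every label that is kept belongs to $\Ll_j$. Indeed, $\sigma$ is the label of a point of $\Lambda_{j-1}$ and $c\in\Cc_j$. Thus every integer vector with the extended label lies in $\Lambda_j$, and the test shows that one of them is within distance $R$ of $y$.

Conversely, let $x\in\Lambda_j$ satisfy $\norm{y-x}_p\le R$. Then $\sigma:=\lab_{j-1}(x)$ lies in $\Ll_{j-1}$. The integer vector $z:=y'-x$ has
\[
\norm{z}_p\le R+N^{1/p}/2\le\rho N^{1/p}.
\]
By Fact~\ref{fact:markov}, $w:=z_v\bmod P$ lies in $\Bb_{j-1}$ for at least $(1-\delta_j)n$ blocks $v$. For such a block, linearity gives
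\[
\pi_{j-1}(w)=\pi_{j-1}(y'_v)-\sigma_v,\qquad h_j(x_v)=h_j(y'_v)-h_j(w),
\]
and hence $h_j(x_v)\in S_v$. So Step~2 finds the codeword $(h_j(x_v))_v$, and Step~3 keeps $\lab_j(x)$.

The size bound follows from Step~2. The time bound follows from (C3) and $P^b=Q^{sB}$.
\end{proof}

\begin{remark}
As in~\cite{JQST20}, pruning prevents any growth of the lists inside the Johnson radius. Let $p=2$ and suppose also that $R^2\le(1-\gamma)\rho^2N/2$. Choose one nearby point for each of the $M$ labels in $\Ll_j$. By Lemma~\ref{lem:dist}, these points are pairwise more than $\rho\sqrt N$ apart. The sum of their squared pairwise distances is at most $M^2R^2$. Hence $\binom M2\rho^2N\le M^2R^2$, and so $M\le1/\gamma$ at every level.
\end{remark}

\subsection{Decoding the Whole Cascade}

\begin{lemma}[Cascade Decoding]\label{lem:cascade}
Every $\ell_p$ ball of radius $(\rho-1/2)N^{1/p}$ contains at most $K^J$ points of $\Lambda$. They can be found in time $(QN)^{O(1)}$, where the exponent depends only on $P,B,\eta$.
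\end{lemma}
\begin{proof}
Take $R=(\rho-1/2)N^{1/p}$. Applying Lemma~\ref{lem:step} $J$ times gives $\Ll_J$, which has size at most $K^J$. Inverting $H$ turns $\Ll_J$ into a list of vectors $a\in\{0,\dots,P-1\}^N$. Every $x\in\Lambda$ within distance $R$ of $y$ is congruent modulo $P$ to one of them.

Fix $a$, and suppose that $x=a+Px'$ is such a point. Let $P'$ be an inverse of $P$ modulo $2^I$, and put $x'':=x'+P'a$. Then
\[
x''=P'x+(1-P'P)x'\in T_\alpha ,
\]
because $x\in T_\alpha$ and $2^I\Z^N\subseteq T_\alpha$. Moreover,
\[
\Big\lVert\frac{y-a}{P}+P'a-x''\Big\rVert_1=\frac{\norm{y-x}_1}{P}\le\frac{N^{1-1/p}R}{P}\le\alpha N .
\]
The decoder of Lemma~\ref{lem:tail}, run on $(y-a)/P+P'a$, therefore returns $x''$, and this determines $x$. Thus each $a$ accounts for at most one point. We discard any output that is not in $\Lambda$ or is farther than $R$ from $y$. The counting argument applies equally to a center $y$ that is not rational.
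\end{proof}

\section{Constructing the Building Blocks}\label{sec:blocks}

\subsection{The Inner Map}

\begin{proof}[Proof of Lemma~\ref{lem:inner}]
By Fact~\ref{fact:count} and the definition of $\rho$,
\begin{equation}\label{eq:ball}
|\Bb_j|\le\big(\omega_p\theta^j(\rho+1)\big)^b\le\big(\theta^{j-1}\sqrt P\big)^b=P^{k_j-m}.
\end{equation}
Identify $\F_P^b$ with the field $\F_{P^b}$, and choose
\[
H(w)=\sum_{i=0}^{B}a_iw^{P^i}
\]
with independent uniform coefficients $a_i\in\F_{P^b}$. This map is $\F_P$-linear, and $H(w)$ is uniform for each $w\ne0$. If $w_0,\dots,w_B$ are linearly independent over $\F_P$, then their Moore matrix $(w_u^{P^i})_{u,i}$ is invertible. In that case $H(w_0),\dots,H(w_B)$ are independent and uniform. We bound three probabilities of failure.

\emph{Invertibility.} A union bound over the $(P^b-1)/(P-1)$ one-dimensional subspaces shows that $H$ is singular with probability less than $1/(P-1)\le1/2$.

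\emph{Property (i).} For fixed $j$, this fails with probability at most $|\Bb_j|P^{-k_j}\le P^{-m}$, by~\eqref{eq:ball}.

\emph{Property (ii).} A set of more than $\ell=P^B$ vectors contains $B+1$ linearly independent ones. A fixed independent $(B+1)$-tuple has a common image under $\pi_j$ with probability $P^{-k_jB}$. Since $k_j\le Bm$, the probability of failure for fixed $j$ is at most
\[
|\Bb_j|^{B+1}P^{-k_jB}\le P^{k_j-m(B+1)}\le P^{-m}.
\]

The total is less than $1/2+2JP^{-m}=1/2+BP^{-m}<1$, so a suitable $H$ exists in this family. The family has $P^{b(B+1)}$ members. Each can be checked in time $P^{O(b)}$ by tabulating it.
\end{proof}

\subsection{The Tail Lattice}

We need binary codes whose redundancy tends to zero with the error rate, uniformly in the block length. The next lemma is standard, and we prove it in Appendix~\ref{app:codes}.

\begin{lemma}\label{lem:binary}
There are absolute constants $\delta_0,c_0,N_0>0$ such that the following holds for $N\ge N_0$ and every integer $1\le t\le\delta_0N$. One can construct in time $N^{O(1)}$ a binary matrix $A$ with $N$ columns and at most $c_0(t/N)^{1/5}N$ rows. Every $w\in\F_2^N$ of weight at most $t$ can be recovered from $Aw$ in time $N^{O(1)}$.
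\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Take $\alpha_0$ to be a positive rational that is at most $\min\{\delta_0/2,1/2\}$. Put $t_i:=\lfloor4\alpha N/2^i\rfloor$. Let $I$ be the number of indices $i\ge1$ with $t_i\ge1$, so that $I=O(\log N)$. For $1\le i\le I$, let $A_i$ be the matrix given by Lemma~\ref{lem:binary} for $t=t_i$, viewed as an integer matrix. Define
\[
T_\alpha:=\{x\in\Z^N:\ A_ix\equiv0\pmod{2^i}\text{ for }1\le i\le I\}.
\]
This lattice contains $2^I\Z^N$, and
\[
\log_2\det T_\alpha\ \le\ \sum_{i\ge1}i\cdot c_0\,(4\alpha2^{-i})^{1/5}N\ =\ O(\alpha^{1/5}N).
\]
This proves (i).

For (ii), let $x\in T_\alpha$ satisfy $\norm{y-x}_1\le\alpha N$. We recover the binary digits of $x$ in order. Suppose we know $a=x\bmod2^{i-1}$, starting from $a=0$ when $i=1$. Write $x=a+2^{i-1}x'$, and let $w$ be the coordinatewise rounding of $(y-a)/2^{i-1}$. The vectors $w$ and $x'$ can differ only in coordinates where $y-x$ has absolute value at least $2^{i-2}$. There are at most $t_i$ such coordinates.

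If $i\le I$, the congruence $A_ix\equiv0\pmod{2^i}$ shows that $A_ia$ is divisible by $2^{i-1}$ and that
\[
A_ix'\equiv A_ia/2^{i-1}\pmod2 .
\]
We therefore know $A_i(w-x')\bmod2$. Lemma~\ref{lem:binary} recovers $(w-x')\bmod2$, and this gives $x\bmod2^i$.

If $i=I+1$, then $t_i=0$. Hence $w=x'$, and we have found $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Take $T=T_{\alpha_0}$ and $c=\alpha_02^{-c_1\alpha_0^{1/5}}$. Then $R_p\le\alpha_0N^{1/p}$. By H\"older's inequality, a vector of $\ell_p$ norm at most $R_p$ has $\ell_1$ norm at most $\alpha_0N$. Both claims now follow from Lemma~\ref{lem:tail}.
\end{proof}

\section{Choosing Parameters}\label{sec:params}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\zeta\in(0,1)$ such that $(1-\zeta)(1+\zeta)^{-5}\ge1-\eps$.

\medskip
\noindent\textbf{The constants.}\enspace
We make three choices, in this order.
\begin{center}
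\fbox{\begin{minipage}{0.88\textwidth}
$P$: an odd prime with $\sqrt P\ge6\omega_p/\zeta$, \ $P^{-1/2}\le\alpha_0$, \ and $2^{c_1P^{-1/10}}\le1+\zeta$.

\smallskip
$B$: an even integer with $\theta=P^{1/B}\le1+\zeta$.

\smallskip
$\eta$: a rational in $(0,1)$ with $P^\eta\le1+\zeta$.
\end{minipage}}
\end{center}
Put $X:=\sqrt P/(\theta\omega_p)$. Then $X\ge3/\zeta$ and $X-2\le\rho\le\sqrt P$. It follows that
\[
\rho\ge1,\qquad\alpha\le P^{-1/2}\le\alpha_0,\qquad\rho-1/2\ge(1-\zeta)X .
\]

\noindent\textbf{The dimension.}\enspace
Given a large $N$, let $\nu$ be least such that $Q=P^\nu>N$. Then $Q\le PN$ and $b=Bs\nu=O(\log N)$. Put $n=\lfloor N/b\rfloor$ and $N'=nb$. Since $sn\le N<Q$, all assumptions of Section~\ref{sec:cascade} hold in dimension $N'$ once $N$ is large.

Let $\Lambda'\subseteq\Z^{N'}$ be the resulting lattice, and set
\[
R:=(\rho-1/2)(N')^{1/p},\qquad D:=2\rho N,\qquad\Lambda:=\Lambda'\oplus(D\Z)^{N-N'} .
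\]
Because $D>2R$, the last $N-N'$ coordinates of a lattice point within distance $R$ of $y$ are determined by rounding. Claims (i)--(iii) now follow from Lemmas~\ref{lem:dist} and~\ref{lem:cascade}. The inner map is found in time $P^{O(Bb)}=N^{O_{p,\eps}(1)}$. The fields and the remaining congruences can also be constructed within this time.

\medskip
\noindent\textbf{The radius.}\enspace
The extra coordinates multiply the determinant by $D^{N-N'}=2^{O(\log^2N)}$. Lemma~\ref{lem:det} and our choices therefore give
\[
(\det\Lambda)^{1/N}\le(1+o(1))\,e^{1/p}\sqrt P\,(1+\zeta)^3 .
\]
On the other hand,
\[
R\ge(1-o(1))\,\frac{1-\zeta}{1+\zeta}\cdot\frac{\sqrt P}{\omega_p}\,N^{1/p}.
\]
Combining these bounds with~\eqref{eq:reff}, we obtain for all large $N$ that
\[
\frac{R}{r_p(\Lambda)}\ \ge\ \frac{1-\zeta}{(1+\zeta)^5}\,e^{-1/p}\ \ge\ e^{-1/p}-\eps .\qedhere
\]
\end{proof}

For $p=2$, the packing density of $\Lambda$ is
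\[
\big(\lambda_1/(2r_2)\big)^N\ \ge\ \big((e^{-1/2}-\eps)/2\big)^N .
\]
Since $\log_2(2\sqrt e)<1.7214$, this gives the density stated in the introduction.

\appendix
\section{Explicit Binary Codes}\label{app:codes}

\begin{proof}[Proof of Lemma~\ref{lem:binary}]
Put $\delta=t/N$ and $\mu=\lceil\log_2N\rceil$. It suffices to construct a binary linear code of length $N$ and codimension $O(\delta^{1/5}N)$ that corrects $t$ errors in polynomial time. We then let $A$ be its parity check matrix. Given $Aw$, Gaussian elimination finds some $w'$ with $Aw'=Aw$, and decoding $w'$ yields the codeword $w'-w$.

\medskip
\noindent\textbf{Case $\delta\le\mu^{-2}$.}\enspace
Pad a word with zeros and read it as $\lceil N/\mu\rceil$ symbols of $\F_{2^\mu}$. Require these symbols to lie in a Reed--Solomon code with $2t\le N/\mu$ check symbols. At most $t$ symbols are affected by $t$ bit errors, so the usual decoder applies. The codimension is at most $2t\mu\le2\sqrt\delta\,N$.

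\medskip
\noindent\textbf{Case $\delta>\mu^{-2}$.}\enspace
We use concatenation~\cite{For66}. Put $\gamma=\delta^{1/4}$, and let $h$ be the binary entropy function. Varshamov's greedy algorithm finds, in time $2^{O(\mu)}$, a binary linear code of length $2\mu$, distance greater than $4\gamma\mu$, and dimension
\[
k\ge2\mu(1-h(2\gamma))-1 .
\]
If $\delta_0$ is small enough, then $k\ge\mu$.

Take an outer Reed--Solomon code over $\F_{2^k}$ of length $n'=\lfloor N/(2\mu)\rfloor$ with $2t'$ check symbols, where $t'=\lfloor t/(2\gamma\mu)\rfloor$. This is possible because $n'\le2^k$ and, for small $\delta_0$ and large $N$, we have $2t'\le\delta^{3/4}N/\mu\le n'$. Concatenate the two codes, and set the fewer than $2\mu$ remaining coordinates to zero.

At most $t'$ blocks contain more than $2\gamma\mu$ errors. Exhaustive search decodes every other block correctly, and the outer decoder corrects the rest. The codimension is at most
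\[
n'\big(2\mu\,h(2\gamma)+1\big)+2t'k+2\mu
\ \le\ N\Big(h(2\delta^{1/4})+\frac1{2\mu}+2\delta^{3/4}\Big)+2\mu .
\]
We have $1/\mu<\sqrt\delta$, and $2\mu\le N/\mu$ for large $N$. The right-hand side is therefore $O(\delta^{1/5}N)$.
\end{proof}

\end{document}
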